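# Nearly linear hardness for rooted vertex connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rooted $k$-Connectivity asks for a cheapest subgraph of an undirected graph in which every terminal has $k$ internally disjoint paths to a root. Nutov gave an $O(k\log k)$-approximation in 2009, while the best known hardness factor was $k^{1/5-\varepsilon}$. We prove hardness $k^{1-\varepsilon}$, which determines the exponent of $k$. Using the Unique Games Theorem, we sharpen this to $\Omega(k/\log k)$. We also determine the exact approximation threshold for every fixed number $\tau$ of terminals: it equals $\tau$, in both undirected and directed graphs. The proofs apply the large-gap sparsification idea of Lee and Manurangsi to constraints that are walks in a 2-CSP.

## 1. Introduction

In **Rooted $k$-Connectivity** we are given an undirected graph with nonnegative edge costs, a root $r$, and a set $T$ of $\tau$ terminals. We seek a cheapest subgraph that contains $k$ internally vertex-disjoint $t$–$r$ paths for every $t\in T$. In an *augmentation instance*, the zero-cost edges already give every terminal $k-1$ such paths.

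The problem is the single-source case of vertex-connectivity survivable network design (**VC-SNDP**), where each pair of terminals has its own requirement of at most $k$ paths. In **Subset $k$-Connectivity**, every pair of terminals requires $k$ paths.

### Previous results

Nutov [Nut1] gave an $O(k\log k)$-approximation for Rooted $k$-Connectivity and an $O(k)$-approximation for augmentation instances. Subset $k$-Connectivity has an $O(k\log k)$-approximation when $\tau\ge2k$ [Nut2]. For VC-SNDP the best ratio is $O(k^3\log\tau)$, due to Chuzhoy and Khanna [CK].

It has been open whether the roughly linear dependence on $k$ in Nutov's bound is necessary. Hardness $k^{\Omega(1)}$ was proved for VC-SNDP in [CCK] and for the rooted problem in [CLNV]. Up to an arbitrarily small loss, the exponent for the rooted problem was raised to $1/10$ by Laekhanukit [Lae1], to $1/7$ by Manurangsi [Man], and to $1/5$ by Minzer and Zheng [MZ]. For VC-SNDP the best hardness was $k^{1/3-\varepsilon}$ [MZ], and the best integrality gap for the standard LP was $\Omega(k^{1/3}/\log k)$ [CCK].

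Solving one minimum-cost flow problem per terminal gives a $\tau$-approximation for the rooted problem. This also works in directed graphs, where the problem is called $k$-connected directed Steiner tree. Liao, Chen, Laekhanukit and Zhang [LCLZ] proved hardness $\Omega(\tau/\log\tau)$ for both versions, and $\Omega(\tau)$ under the Strongish Planted Clique Hypothesis.

### New results

**Theorem 1.** Assume $\mathrm{NP}\not\subseteq\mathrm{BPP}$.

- **(a)** For every $\varepsilon>0$ and every sufficiently large fixed $k$, Rooted $k$-Connectivity has no polynomial-time $k^{1-\varepsilon}$-approximation.
- **(b)** There is an absolute constant $c_0>0$ such that, for every sufficiently large fixed $k$, it has no polynomial-time $(c_0k/\log k)$-approximation.

Both statements hold for augmentation instances.

**Theorem 2.** Assume $\mathrm{NP}\not\subseteq\mathrm{BPP}$. For every fixed $\tau\ge2$ and $\varepsilon>0$, Rooted $k$-Connectivity with $\tau$ terminals and $k$ part of the input has no polynomial-time $(\tau-\varepsilon)$-approximation. The same holds in directed graphs, for both arc-disjoint and vertex-disjoint paths.

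**Corollary 3.** The hardness factors of Theorem 1 hold for VC-SNDP, and for Subset $k$-Connectivity with $\tau\ge2k$. Unconditionally, the setpair LP for Rooted $k$-Connectivity has integrality gap $\Omega(k/\log k)$.

Theorem 1(b) and its extensions in Corollary 3 use Khot's Unique Games Conjecture [Kho], which is proved in the recent preprint [OAI]. Nothing else in the paper depends on that preprint.

Theorem 2 is exactly tight. Theorem 1 determines the exponent of $k$ but not the logarithmic factors. A factor $O(\log k)$ remains for augmentation instances, and $O(\log^2k)$ for general rooted instances. For VC-SNDP the exponent now lies between 1 and 3.

### The method

Lee and Manurangsi [LM] obtained tight hardness for bounded-degree 2-CSP by randomly sparsifying an instance whose gap is *far larger* than the gap they wanted to keep. Each sampled constraint is then so unlikely to be satisfied that very few samples pay for a union bound over all assignments. This removes the usual logarithmic loss and gives the sharp constant.

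We use this idea for a covering problem whose constraints are *chains*, that is, walks through $\ell$ variables of a 2-CSP with $W$ labels. A solution buys labels, and each chain must have a consistent sequence of bought labels. Chains have two useful properties.

1. Even when many labels are bought, a typical sampled chain is satisfied with probability exponentially small in $\ell$ (Sections 5 and 6). This is the oversized gap that the sparsification needs (Section 3).
2. A chain can be checked by one augmenting path in a bipartite graph with $O(\ell W)$ vertices. If each variable lies in $D$ chains, connectivity $k=O(\ell W+\ell D)$ suffices (Section 4). The earlier reduction from degree-$D$ label cover needed $k=O(D^3W+D^4)$ [Lae1].

For Theorem 1(b) we take $D=W$ and $\ell=\lceil\ln W\rceil$, and obtain a gap of $\Omega(W)$.

Several other ingredients have precedents. A direct union bound over sets of labels appears in [Man]. Padding with free paths comes from [KKL], and simulating arcs by split vertices comes from [LN]. Using one terminal for many disjoint constraints comes from [LCLZ]. Section 6 uses the long-code reduction of [KKMO] with the expander predicate of [LM], here of constant degree, and analyzes walks in the style of [AKS].

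## 2. Games and chains

A **game** $\Pi$ has a set $V$ of variables, each with label set $[W]$, and a multiset $E$ of constraints $(u,v,R)$ with $u\ne v$ and $R\subseteq[W]^2$. We require that:

- every variable occurs in a constraint;
- $E$ is invariant under the reversal $(u,v,R)\mapsto(v,u,R^{\mathsf T})$;
- every $R$ contains the graph of a permutation of $[W]$.

The value $\operatorname{val}(\Pi)$ is the largest fraction of constraints satisfied by one labeling of $V$. The game is **unique** if every $R$ is the graph of a permutation.

A **chain** of length $\ell$ is a sequence $c=(v_1,R_1,v_2,\dots,R_{\ell-1},v_\ell)$ of variables and relations. A tuple $(a_1,\dots,a_\ell)$ is *consistent* for $c$ if $(a_i,a_{i+1})\in R_i$ for all $i<\ell$. Since our relations contain permutations, every chain has a consistent tuple.

Let $\pi(v)$ be the fraction of constraints that start at $v$. A *random walk* picks $v_1\sim\pi$ and then, $\ell-1$ times, follows a uniformly random constraint leaving the current variable. This gives a random chain in which every $v_i$ has law $\pi$ and every step is uniform in $E$.

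For $f:V\times[W]\to\mathbb R_{\ge0}$, define
$$|f|_v=\sum_af(v,a),\qquad (Mf)(v,b)=\mathbb E\sum_{a:(a,b)\in R}f(u,a),$$
where the expectation is over a uniform constraint $(u,v,R)$ ending at $v$. Then
$$\mathbb E_{v\sim\pi}|g\cdot Mf|_v=\mathbb E_{(u,v,R)\in E}\sum_{(a,b)\in R}f(u,a)g(v,b).\tag{1}$$
More generally, given nonnegative functions $q_1,\dots,q_\ell$, put $f_1=q_1$ and $f_{i+1}=q_{i+1}\cdot Mf_i$. Induction and the Markov property give, for a random walk $c$,
$$\mathbb E_c\sum_{a\text{ consistent for }c}\ \prod_{i=1}^\ell q_i(v_i,a_i)=\mathbb E_{v\sim\pi}|f_\ell|_v.\tag{2}$$

For $q:V\times[W]\to[0,1]$, let
$$Z_c(q)=\sum_{a\text{ consistent for }c}\ \prod_{i=1}^\ell q(v_i,a_i).$$

**Definition.** The game $\Pi$ is **$(\ell,B,\beta,\gamma)$-sound** if every $q:V\times[W]\to[0,1]$ with $\mathbb E_{v\sim\pi}|q|_v\le B$ satisfies $\Pr_c[Z_c(q)>\gamma]\le\beta$, where $c$ is a random walk of length $\ell$.

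We use two sources of hardness.

**Fact A** (Minzer and Zheng [MZ]). For every $\alpha>0$, every sufficiently large power of two $W$, and every $\zeta>0$, it is NP-hard to distinguish games with $W$ labels and value at least $1-\zeta$ from those with value at most $2W^{\alpha-1}$.

The result in [MZ] concerns bipartite projection games and has soundness $W^{\alpha-1}$. To obtain our form, pad both alphabets to $\mathbb Z_W$. Replace each relation $R$ by the $W$ relations $R\cup\{(a,a+j):a\in\mathbb Z_W\}$ for $j\in\mathbb Z_W$, and add reversals. The value does not decrease, and it increases by at most $1/W$.

**Fact B** (Unique Games Theorem [OAI]). For all $\zeta,s>0$ there is $K$ such that it is NP-hard to distinguish unique games with $K$ labels and value at least $1-\zeta$ from those with value at most $s$.

As usual, any constraint weights can be removed by rounding and duplication. All parameters $W,\ell,D,K$ below are constants independent of the input size.

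## 3. Sparsification

A **chain system** has a set $U$ of $n$ variables and $D$ *layers*. Each layer is a collection of chains of length $\ell$ in which every variable of $U$ occurs exactly once.

A set $S\subseteq U\times[W]$ *satisfies* a chain on $u_1,\dots,u_\ell$ if some consistent tuple has $(u_i,a_i)\in S$ for all $i$. A *cover* is a set that satisfies every chain in every layer. Let $\operatorname{cov}$ be the minimum size of a cover.

**Lemma 4.** Fix $W$, $D$ and $\ell\ge2$. A randomized polynomial-time algorithm turns a game $\Pi$ into a chain system with $D$ layers and $n$ variables, with the following properties.

1. If $\operatorname{val}(\Pi)\ge1-\zeta$, then $\operatorname{cov}\le(1+2D\ell\zeta)n$.
2. If $\Pi$ is $(\ell,2B,\beta,\gamma)$-sound, where $0<B\le W$, $\beta<1/2$ and $\gamma\le1$, then
$$\Pr[\operatorname{cov}\le Bn]\le\left[\left(\frac{eW}{B}\right)^{B}\left(e\,\gamma^{(1-2\beta)/\ell}\right)^{D}\right]^n.\tag{3}$$

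*Proof.* Let $\Lambda=|E|^{\ell-1}$. There are at most $\Lambda$ walks, and each has probability at least $1/\Lambda$. Form a multiset $\mathcal C$ containing $\lceil\Lambda\Pr[c]\rceil$ copies of each walk $c$. Its size $m$ lies in $[\Lambda,2\Lambda]$. The uniform distribution on $\mathcal C$ therefore gives each walk $c$ a probability between $\Pr[c]/2$ and $2\Pr[c]$.

A *slot* is a member of $\mathcal C$ together with a position in $[\ell]$. Let $N_v$ be the number of slots occupied by $v$, and let $U$ contain $N_v$ copies of each $v\in V$. Then
$$n=\ell m,\qquad N_v/n\ge\pi(v)/2.$$
To build a layer, choose independently for each $v$ a uniformly random bijection from its slots to its copies. Substitute these copies into the chains of $\mathcal C$. Build $D$ layers independently.

*Part 1.* Give every copy the label of its original in an optimal labeling. This uses $n$ pairs. At most $2\ell\zeta m$ members of $\mathcal C$ contain a violated constraint. In each layer, repair each such chain by adding the $\ell$ pairs of a consistent tuple. This adds at most $2D\ell\zeta n$ pairs in total.

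*Part 2.* Fix $S\subseteq U\times[W]$ with $|S|\le Bn$. Let $q(v,a)$ be the fraction of copies $u$ of $v$ with $(u,a)\in S$. Then
$$\mathbb E_{v\sim\pi}|q|_v\le\frac2n\sum_vN_v|q|_v=\frac{2|S|}{n}\le2B.$$
By soundness, at least $(1-2\beta)m$ members of $\mathcal C$ have $Z_c(q)\le\gamma$.

Suppose first that every slot chooses a uniform copy independently. A union bound over consistent tuples shows that $S$ satisfies the chain obtained from $c$ with probability at most $Z_c(q)$. Different members of $\mathcal C$ are independent. So $S$ satisfies all of them with probability at most $\gamma^{(1-2\beta)m}$.

An actual layer is this experiment conditioned on all slot-to-copy maps being bijections. That event has probability $\prod_vN_v!/N_v^{N_v}\ge e^{-n}$. Hence $S$ satisfies all $D$ layers with probability at most $(e^n\gamma^{(1-2\beta)n/\ell})^D$.

Finally, the number of sets $S$ is at most $\sum_{j\le Bn}\binom{Wn}{j}\le(eW/B)^{Bn}$. A union bound gives (3). ∎

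## 4. From chains to connectivity

Fix a chain system. In the graph below, the edges called *paid* cost 1. All other edges are *free* and cost 0.

### A bipartite graph

We first build a bipartite graph with sides $P$ and $Q$.

For each $(u,a)\in U\times[W]$, create $p(u,a)\in P$ and $\mathrm{in}(u,a),\mathrm{out}(u,a)\in Q$. Join $p(u,a)$ to $\mathrm{in}(u,a)$ by a free edge and to $\mathrm{out}(u,a)$ by a paid edge. These are the only paid edges, so sets of paid edges correspond to sets $S\subseteq U\times[W]$.

For each chain $c=(u_1,R_1,\dots,u_\ell)$, create $\mathrm{src}_c\in P$, $\mathrm{snk}_c\in Q$, and $z_c(i,a)\in P$ for all $i\in[\ell]$ and $a\in[W]$. Add free edges joining:

- $\mathrm{src}_c$ to $\mathrm{in}(u_1,a)$, for all $a$;
- $z_c(i,a)$ to $\mathrm{out}(u_i,a)$, for all $i,a$;
- $z_c(i,a)$ to $\mathrm{in}(u_{i+1},b)$, for $i<\ell$ and $(a,b)\in R_i$;
- $z_c(\ell,a)$ to $\mathrm{snk}_c$, for all $a$.

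Put
$$A_c=\{\mathrm{src}_c\}\cup\{p(u_i,a),\,z_c(i,a):i\in[\ell],\,a\in[W]\}.$$
Thus $|A_c|=2\ell W+1$.

**Lemma 5.** The set $A_c$ can be matched into $Q$ using free edges and the paid edges in $S$ if and only if $S$ satisfies $c$.

*Proof.* Consider the subgraph on $A_c$ and its neighbors in $Q$. Match each $p(u_i,a)$ to $\mathrm{in}(u_i,a)$ and each $z_c(i,a)$ to $\mathrm{out}(u_i,a)$. This is a matching because the $u_i$ are distinct. It uses only free edges and misses only $\mathrm{src}_c$ and $\mathrm{snk}_c$. So $A_c$ can be matched exactly when there is an augmenting path between these two vertices.

An alternating path from $\mathrm{src}_c$ first enters some $\mathrm{in}(u_1,a)$. From any $\mathrm{in}(u_i,a)$, its only possible continuation is
$$\mathrm{in}(u_i,a)\to p(u_i,a)\to\mathrm{out}(u_i,a)\to z_c(i,a),$$
which requires $(u_i,a)\in S$. If $i<\ell$, it then moves to some $\mathrm{in}(u_{i+1},b)$ with $(a,b)\in R_i$. If $i=\ell$, it moves to $\mathrm{snk}_c$. Thus augmenting paths correspond exactly to consistent tuples whose pairs all lie in $S$. ∎

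### Root and terminals

Partition the chains into *bundles*, so that chains in the same bundle share no variable. For each bundle create a terminal $t$, and let $A_t$ be the union of the sets $A_c$ over that bundle. Call distinct terminals $t,t'$ *rivals* if $A_t\cap A_{t'}\ne\emptyset$. Let $k$ be any integer such that
$$k>|A_t|+\#\{\text{rivals of }t\}\quad\text{for every }t.\tag{4}$$

Add a root $r$ adjacent to all of $Q$. Join each terminal $t$ to all of $A_t$ and to all its rivals. Finally, give $t$ new *pad* vertices, each adjacent only to $t$ and $r$, until $t$ has degree exactly $k$. By (4), every terminal has at least one pad. All these edges are free.

**Lemma 6.** The optimum of this Rooted $k$-Connectivity instance equals $\operatorname{cov}$. If every bundle is a single chain, it is an augmentation instance.

*Proof.* Let $S$ be a cover and $t$ a terminal. The sets $A_c$ in its bundle are disjoint and have disjoint neighborhoods in $Q$. By Lemma 5 there is a matching $\phi:A_t\to Q$ using free edges and $S$. The following $k$ paths are internally disjoint:

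- $t,x,\phi(x),r$, for each $x\in A_t$;
- $t,t',y,r$, for each rival $t'$, where $y$ is a pad of $t'$;
- $t,y,r$, for each pad $y$ of $t$.

Conversely, suppose that the free edges and $S$ contain $k$ internally disjoint $t$–$r$ paths. Since $t$ has degree $k$, each of its neighbors is the first internal vertex of one path. Consider the path that begins $t,x$ with $x\in A_t$. Its next vertex is either in $Q$ or a rival of $t$. Every rival already lies on another path, so the next vertex is in $Q$. These second edges match $A_t$ into $Q$. By Lemma 5, $S$ satisfies every chain in the bundle of $t$.

For a single-chain bundle, the free matching in the proof of Lemma 5 covers all but one vertex of $A_t$. It therefore gives $k-1$ free paths. ∎

**Directed version.** Delete the edges between rivals, and add pads to restore degree $k$. Orient the edges as $r\to Q\to P\to T$ and $r\to\text{pad}\to T$. Each terminal has in-degree $k$, and each vertex of $Q$ has in-degree 1. Hence $k$ arc-disjoint $r$–$t$ paths give a matching of $A_t$ into $Q$. Conversely, such a matching gives $k$ internally vertex-disjoint paths. So the optimum is again $\operatorname{cov}$, under either notion of disjointness.

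**Proposition 7.** Fix $W$, $\ell\ge2$, $0<B\le W$ and $k\ge3\ell W$. A randomized polynomial-time algorithm maps a game $\Pi$ with $W$ labels to a number $n$ and an augmentation instance of Rooted $k$-Connectivity such that:

1. if $\operatorname{val}(\Pi)\ge1-1/(2\ell W)$, the optimum is at most $2n$;
2. if $\Pi$ is $(\ell,2B,1/4,e^{-6\ell})$-sound, the optimum exceeds $Bn$ with probability at least $1-e^{-W}$.

*Proof.* Apply Lemma 4 with $D=W$, and then Lemma 6 with single-chain bundles. A terminal has at most $\ell(W-1)$ rivals. Since $2\ell W+1+\ell(W-1)<3\ell W$, condition (4) holds.

Part 1 follows from Lemma 4(1). For part 2, we have $(eW/B)^B\le e^W$. The bracket in (3) is therefore at most $e^W(e\cdot e^{-3})^W=e^{-W}$. ∎

A $(B/2)$-approximation algorithm distinguishes these two cases with bounded error. It remains to supply sound games.

## 5. Proofs of Theorems 1(a) and 2

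**Lemma 8.** Suppose $\operatorname{val}(\Pi)\le s$. Let $\ell\ge2$, $B>0$, $0<\beta<1$ and $C=3\ell/\beta$. Then $\Pi$ is $(\ell,B,\beta,\gamma)$-sound for
$$\gamma=C^2B\,(4sC^2B)^{\ell-1}.$$

*Proof.* Suppose $f,g\ge0$ satisfy $|f|_v\le F$ and $|g|_v\le G$ for all $v$. Label the variables independently, giving $v$ the label $a$ with probability at least $f(v,a)/(2F)+g(v,a)/(2G)$. The expected fraction of satisfied constraints is at most $s$. By (1),
$$\mathbb E_{v\sim\pi}|g\cdot Mf|_v\le4sFG.\tag{5}$$

Now take $q$ with $\mathbb E_{v\sim\pi}|q|_v\le B$. Define
$$V_1=\{v:|q|_v\le CB\},\qquad f_1=q\mathbf 1_{V_1},\qquad F_i=CB(4sC^2B)^{i-1}.$$
Markov's inequality gives $\pi(V_1)\ge1-1/C$.

Suppose $f_i$ has been defined and $|f_i|_v\le F_i$ for all $v$. By (5),
$$\mathbb E_{v\sim\pi}|f_1\cdot Mf_i|_v\le4sF_iCB=F_{i+1}/C.$$
Set
$$V_{i+1}=\{v\in V_1:|f_1\cdot Mf_i|_v\le F_{i+1}\},\qquad f_{i+1}=(q\mathbf 1_{V_{i+1}})\cdot Mf_i.$$
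Then $\pi(V_{i+1})\ge1-2/C$, and $|f_{i+1}|_v\le F_{i+1}$ for all $v$.

Let $\mathcal G$ be the event that a random walk has $v_i\in V_i$ for all $i$. It fails with probability at most $2\ell/C$. By (2), $\mathbb E[Z_c(q)\mathbf 1_{\mathcal G}]\le F_\ell$. Since $\gamma=CF_\ell$, Markov's inequality gives
$$\Pr[Z_c(q)>\gamma]\le(2\ell+1)/C\le\beta.\qquad∎$$

**Proof of Theorem 1(a).** We may assume $\varepsilon<1$. Put $\alpha=\varepsilon/4$ and $\ell=\lceil1/\alpha\rceil+1$. Let $W$ be the largest power of two with $3\ell W\le k$, and put $B=W^{1-3\alpha}$. Apply Fact A with $\zeta=1/(2\ell W)$.

In the NO case, Lemma 8 shows that the game is $(\ell,2B,1/4,\gamma)$-sound with
$$\gamma=O_\alpha\big(W\cdot W^{-2\alpha(\ell-1)}\big)=O_\alpha(1/W).$$
For large $k$ this is at most $e^{-6\ell}$. Proposition 7 then gives hardness $B/2$, which is at least $k^{1-\varepsilon}$ for large $k$. ∎

**Proof of Theorem 2.** Choose $0<\alpha<1/10$ such that $(1-5\alpha)\tau/(1+\alpha)>\tau-\varepsilon$. Set
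$$\ell=\lceil1/\alpha\rceil,\quad D=\tau,\quad B=(1-5\alpha)\tau,\quad\zeta=\frac{\alpha}{2\tau\ell}.$$
Take a game from Fact A, with $W$ large in terms of $\alpha$ and $\tau$, and apply Lemma 4. Make each layer one bundle, and take the least $k$ satisfying (4). Lemma 6, or its directed version, gives a polynomial-size instance with exactly $\tau$ terminals and optimum $\operatorname{cov}$.

In the YES case, $\operatorname{cov}\le(1+\alpha)n$.

In the NO case, Lemma 8 shows that the game is $(\ell,2B,\alpha,\gamma)$-sound with $\gamma=O(W^{-(1-\alpha)(\ell-1)})$. Here and below, the implied constants depend only on $\alpha$ and $\tau$. Since $(\ell-1)/\ell\ge1-\alpha$,
$$\gamma^{(1-2\alpha)/\ell}=O\big(W^{-(1-\alpha)^2(1-2\alpha)}\big)=O\big(W^{-(1-4\alpha)}\big).$$
The bracket in (3) is therefore
$$O\big(W^{B-(1-4\alpha)\tau}\big)=O(W^{-\alpha\tau}),$$
which is below $1/100$ for large $W$. So $\operatorname{cov}>(1-5\alpha)\tau n$ with probability at least $0.99$. The ratio between the two cases exceeds $\tau-\varepsilon$. ∎

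## 6. Proof of Theorem 1(b)

We now construct games that remain sound when a constant fraction of all labels is bought. Fix a large integer $W$, and set
$$d=40,\quad\eta=(2de^8)^{-2},\quad\theta=(\eta/10)^4,\quad\ell=\lceil\ln W\rceil,\quad\delta=\eta^{\ell-1}/\ell^2.$$
The numbers $d$, $\eta$ and $\theta$ are absolute constants.

### Analytic tools

Let $H$ be a simple $d$-regular graph on $\mathbb Z_W$ whose nontrivial normalized eigenvalues have absolute value at most $1/3$. Such a graph exists for all large $W$ by Friedman's theorem [Fri], since $2\sqrt{39}/40<1/3$.

Write $\mu$ for the uniform measure on $\mathbb Z_W^K$. For $X\subseteq\mathbb Z_W^K$, the *degree-$\Delta$ influence* of coordinate $j$ on $X$ is $\sum|\widehat{\mathbf 1_X}(\chi)|^2$, summed over all $\chi\in\mathbb Z_W^K$ that have $\chi_j\ne0$ and at most $\Delta$ nonzero entries. These influences sum to at most $\Delta$, and translating $X$ does not change them.

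**Fact C.** There are $\Delta\ge1$ and $\kappa>0$, depending only on $H$ and $\delta$, such that the following holds for every $K$. Let $x\in\mathbb Z_W^K$ be uniform, and let each $y_j$ be an independent uniform $H$-neighbor of $x_j$. If no coordinate has degree-$\Delta$ influence at least $\kappa$ on both $X$ and $Y$, then
$$\Pr[x\in X,\ y\in Y]\le(\mu(X)\mu(Y))^{3/4}+\delta/2.$$

This follows from [DMR, Theorem 3.1]. That theorem bounds the probability, up to an arbitrarily small additive error, by the probability that two $\rho$-correlated standard Gaussians lie in left half-lines of measures $\mu(X)$ and $\mu(Y)$. Here $\rho\le1/3$ is the largest absolute value of a nontrivial normalized eigenvalue of $H$. Gaussian hypercontractivity [OD, Section 11.1] bounds the latter probability by $(\mu(X)\mu(Y))^{1/(1+\rho)}$.

### The game

Let $\mathcal U$ be a unique game with $K$ labels, and write its constraints as $(w,w',\sigma)$. Let $\vec1=(1,\dots,1)\in\mathbb Z_W^K$, and let $[x]=\{x-a\vec1:a\in\mathbb Z_W\}$. Define a game $\Pi$ as follows.

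- The variables are the pairs $(w,[x])$, where $w$ is a variable of $\mathcal U$. The labels of $(w,[x])$ are the $W$ points of the coset $[x]$.
- For each constraint $(w,w',\sigma)$ of $\mathcal U$ and each pair $x,y$ such that $x_j\sim_Hy_{\sigma(j)}$ for all $j$, add a constraint from $(w,[x])$ to $(w',[y])$ with relation
$$\{(x-a\vec1,\ y-b\vec1):a\sim_Hb\}.$$

Each relation is a $d$-regular bipartite graph, so it contains a perfect matching. The constraints are invariant under reversal. Thus $\Pi$ is a game.

We have $\operatorname{val}(\Pi)\ge\operatorname{val}(\mathcal U)$. Indeed, given a labeling $\lambda$ of $\mathcal U$, label $(w,[x])$ by the unique point of $[x]$ whose coordinate $\lambda(w)$ is zero. If $\sigma(\lambda(w))=\lambda(w')$, then every constraint arising from $(w,w',\sigma)$ is satisfied, with $a=x_{\lambda(w)}$ and $b=y_{\lambda(w')}$.

A variable–label pair of $\Pi$ is the same as a pair $(w,x)$. We take inner products and $L_2$ norms with respect to a variable drawn from $\pi$ and a uniform label. Equivalently, $w$ has the stationary law of $\mathcal U$ and $x$ is uniform.

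Put $\bar M=M/d$. By (1),
$$\langle f,\bar Mg\rangle=\mathbb E\big[g(w,x-a\vec1)\,f(w',y-b\vec1)\big].\tag{6}$$
The expectation is over a uniform constraint of $\Pi$ and an independent uniform ordered pair $a\sim_Hb$. The operator $\bar M$ is an average, so it preserves $[0,1]$-valued functions. By (6) and Cauchy–Schwarz, $\|\bar Mg\|\le\|g\|$.

For the next three lemmas, assume
$$\operatorname{val}(\mathcal U)\le\frac\delta2\left(\frac{\kappa}{2\Delta}\right)^2.\tag{7}$$

**Lemma 9.** Let $X,Y$ be sets of pairs $(w,x)$, with sections $X_w,Y_w\subseteq\mathbb Z_W^K$. Then
$$\langle\mathbf 1_Y,\bar M\mathbf 1_X\rangle\le\mathbb E_{(w,w',\sigma)}\big[(\mu(X_w)\mu(Y_{w'}))^{3/4}\big]+\delta.$$

*Proof.* Let $I_w$ be the set of coordinates with degree-$\Delta$ influence at least $\kappa$ on $X_w$ or on $Y_w$. Then $|I_w|\le2\Delta/\kappa$. Call a constraint $(w,w',\sigma)$ *bad* if $\sigma(I_w)\cap I_{w'}\ne\emptyset$.

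Label each $w$ by a uniform element of $I_w$, or arbitrarily if $I_w$ is empty. Each bad constraint is satisfied with probability at least $(\kappa/(2\Delta))^2$. By (7), at most a $\delta/2$ fraction of the constraints are bad.

For every other constraint and every fixed $a,b$, apply Fact C to $X_w+a\vec1$ and $Y_{w'}+b\vec1$, with coordinates aligned by $\sigma$. Averaging in (6) proves the claim. ∎

**Lemma 10.** Let $q$ and $g$ be $[0,1]$-valued, and suppose $|q|_v\le\theta^2W$ for every variable $v$. Then
$$\|q\cdot\bar Mg\|\le\eta\|g\|+\sqrt\delta.$$

*Proof.* For $h:\mathbb Z_W^K\to[0,1]$, put $N(h)=\int_0^1\mu(h>\xi)^{3/4}\,d\xi$. If the support of $h$ has measure at most $\omega>0$, then
$$N(h)\le\int_0^\infty\min\{\omega,\|h\|^2/\xi^2\}^{3/4}\,d\xi=3\omega^{1/4}\|h\|.\tag{8}$$
To evaluate the integral, split it at $\xi=\|h\|/\sqrt\omega$.

Let $J=\{q>\theta\}$. It contains at most a $\theta$ fraction of the labels of each variable, so $\mu(J_w)\le\theta$ for every $w$. Put $f=\mathbf 1_J\cdot\bar Mg$, and write $f_w=f(w,\cdot)$ and $g_w=g(w,\cdot)$.

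Apply Lemma 9 to $X=\{g>\xi\}$ and $Y=\{f>\xi'\}$, and integrate over $\xi,\xi'\in[0,1]$. This gives
$$\|f\|^2=\langle f,\bar Mg\rangle\le\mathbb E_{(w,w',\sigma)}[N(g_w)N(f_{w'})]+\delta.$$
Now use (8), with $\omega=1$ for $g_w$ and $\omega=\theta$ for $f_{w'}$, followed by Cauchy–Schwarz. We obtain
$$\|f\|^2\le9\theta^{1/4}\|g\|\,\|f\|+\delta,$$
and hence $\|f\|\le9\theta^{1/4}\|g\|+\sqrt\delta$. Finally, $q\le\theta+\mathbf 1_J$, so
$$\|q\cdot\bar Mg\|\le\theta\|g\|+\|f\|\le10\,\theta^{1/4}\|g\|+\sqrt\delta=\eta\|g\|+\sqrt\delta.\qquad∎$$

**Lemma 11.** If $W\ge16e^8$, then $\Pi$ is $(\ell,\ \theta^2W/16,\ 1/4,\ e^{-6\ell})$-sound.

*Proof.* Take $q$ with $\mathbb E_{v\sim\pi}|q|_v\le\theta^2W/16$. Call $v$ *light* if $|q|_v\le\theta^2W$, and *heavy* otherwise. The heavy variables have $\pi$-measure at most $1/16$. Let $\mathcal G$ be the event that at least half of the positions $2,\dots,\ell$ of a random walk are light. By Markov's inequality, $\Pr[\mathcal G]\ge7/8$.

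Fix one of the at most $2^{\ell-1}$ light/heavy patterns that make up $\mathcal G$. For $i\ge2$, let $q_i$ equal $q$ on variables of the type prescribed at position $i$, and zero elsewhere. Put $g_1=q$ and $g_{i+1}=q_{i+1}\cdot\bar Mg_i$. All these functions are $[0,1]$-valued.

A heavy step does not increase the norm, and Lemma 10 applies to each light step. Therefore
$$\|g_\ell\|\le\eta^{(\ell-1)/2}+\ell\sqrt\delta=2\eta^{(\ell-1)/2}.$$
By (2), this pattern contributes $Wd^{\ell-1}\,\mathbb E[g_\ell]\le Wd^{\ell-1}\|g_\ell\|$ to $\mathbb E[Z_c(q)]$. Summing over the patterns gives
$$\mathbb E[Z_c(q)\mathbf 1_{\mathcal G}]\le2W(2d\sqrt\eta)^{\ell-1}=2We^{-8(\ell-1)}\le e^{-6\ell}/8.$$
The last step uses $e^{2\ell}\ge W^2\ge16e^8W$. Markov's inequality now gives $\Pr[Z_c(q)>e^{-6\ell}]\le1/8+1/8$. ∎

**Proof of Theorem 1(b).** Given a large $k$, take $W=\lfloor k/(6\ln k)\rfloor$, so that $3\ell W\le k$. Put $B=\theta^2W/32$.

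Apply Fact B with $\zeta=1/(2\ell W)$ and with $s$ equal to the right side of (7). This is legitimate because $\Delta$ and $\kappa$ do not depend on $K$. The game $\Pi$ has polynomial size. In the YES case it has value at least $1-\zeta$. In the NO case it is $(\ell,2B,1/4,e^{-6\ell})$-sound by Lemma 11. Proposition 7 gives hardness
$$B/2=\theta^2W/64=\Omega(k/\log k).\qquad∎$$

## 7. Proof of Corollary 3

**VC-SNDP** contains the rooted problem as a special case.

**Subset $k$-Connectivity.** We replace the root by a clique, in the spirit of [Lae2]. Take the instance of Proposition 7. Replace $r$ by a free clique $\Gamma$ of $2k$ vertices, each joined by free edges to all former neighbors of $r$. The new terminal set is $T\cup\Gamma$. We show that the optimum is unchanged.

Given a cover, every $t\in T$ has $k$ paths to distinct vertices of $\Gamma$ that are disjoint except at $t$. Take two terminals $x,y$ and delete fewer than $k$ objects, each of which is the edge $xy$ or a vertex other than $x,y$. Each of $x,y$ either lies in $\Gamma$ or keeps a path to $\Gamma$. What remains of $\Gamma$ is connected. By Menger's theorem, $x$ and $y$ are joined by $k$ internally disjoint paths.

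Conversely, $k$ internally disjoint paths from $t\in T$ to a vertex of $\Gamma$ yield a matching of $A_t$ into $Q$, exactly as in Lemma 6. So the paid edges of any feasible solution form a cover.

**Integrality gap.** The setpair LP has a variable in $[0,1]$ for each edge. For all disjoint vertex sets $X,Y$ such that $X$ contains a terminal and $r\in Y$, it requires the total value of the $X$–$Y$ edges to be at least $k$ minus the number of vertices outside $X\cup Y$.

In the instance of Proposition 7, give value 1 to the free edges and $1/W$ to the paid edges. This vector costs $n$. To check feasibility, fix a terminal and its chain. Following the permutations contained in the relations gives $W$ consistent tuples that together use each label at each position exactly once. Each tuple, together with the free edges, gives this terminal $k$ disjoint paths. Our vector dominates the average of these $W$ subgraphs, so it satisfies all LP constraints for this terminal.

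Now let $\mathcal U$ have two variables, joined by all $K$ cyclic shifts and their reversals. Its value is $1/K$, so (7) holds for large $K$. Choose $W$ and $B$ as in the proof of Theorem 1(b). By Lemma 11 and Proposition 7, some outcome of the construction has integral optimum greater than $Bn$. The integrality gap is therefore at least $B=\Omega(k/\log k)$. ∎

## References

- **[AKS]** M. Ajtai, J. Komlós, E. Szemerédi. Deterministic simulation in LOGSPACE. STOC 1987.
- **[CCK]** T. Chakraborty, J. Chuzhoy, S. Khanna. Network design for vertex connectivity. STOC 2008.
- **[CK]** J. Chuzhoy, S. Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. *Theory of Computing* 8, 2012.
- **[CLNV]** J. Cheriyan, B. Laekhanukit, G. Naves, A. Vetta. Approximating rooted Steiner networks. *ACM Trans. Algorithms* 11(2), 2014.
- **[DMR]** I. Dinur, E. Mossel, O. Regev. Conditional hardness for approximate coloring. *SIAM J. Comput.* 39(3), 2009.
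- **[Fri]** J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. *Memoirs of the AMS*, 2008.
- **[Kho]** S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.
- **[KKL]** G. Kortsarz, R. Krauthgamer, J. R. Lee. Hardness of approximation for vertex-connectivity network design problems. *SIAM J. Comput.* 33(3), 2004.
- **[KKMO]** S. Khot, G. Kindler, E. Mossel, R. O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? *SIAM J. Comput.* 37(1), 2007.
- **[Lae1]** B. Laekhanukit. Parameters of two-prover-one-round game and the hardness of connectivity problems. SODA 2014.
- **[Lae2]** B. Laekhanukit. An improved approximation algorithm for the minimum-cost subset $k$-connected subgraph problem. arXiv:1104.3923.
- **[LCLZ]** C. Liao, Q. Chen, B. Laekhanukit, Y. Zhang. Almost tight approximation hardness for single-source directed $k$-edge-connectivity. ICALP 2022. arXiv:2202.13088.
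- **[LM]** E. Lee, P. Manurangsi. Hardness of approximating bounded-degree Max 2-CSP and independent set on $k$-claw-free graphs. ITCS 2024.
- **[LN]** Y. Lando, Z. Nutov. Inapproximability of survivable networks. *Theoret. Comput. Sci.* 410, 2009.
- **[Man]** P. Manurangsi. A note on degree vs gap of Min-Rep Label Cover and improved inapproximability for connectivity problems. *Inf. Process. Lett.* 145, 2019.
- **[MZ]** D. Minzer, K. Z. Zheng. Near optimal alphabet-soundness tradeoff PCPs. STOC 2024. arXiv:2404.07441.
- **[Nut1]** Z. Nutov. Approximating minimum-cost connectivity problems via uncrossable bifamilies. *ACM Trans. Algorithms* 9(1), 2012. Preliminary version in FOCS 2009.
- **[Nut2]** Z. Nutov. Approximating subset $k$-connectivity problems. arXiv:1105.4250.
- **[OAI]** OpenAI. The Unique Games Theorem. Preprint, September 2026. github.com/openai/math.
- **[OD]** R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
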